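\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\F}{\mathbb F}
\newcommand{\cT}{\mathcal T}

\title{Kesten's theorem for characters and unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a unitary representation of a countable group. The Markov operator of a symmetric random walk has norm at least as large in $\pi\otimes\bar\pi$ as in the regular representation. We prove that the representation of a character gives equality if and only if the character vanishes outside the amenable radical. This extends Kesten's theorem from normal and invariant random subgroups to all characters.

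For an arbitrary representation of a $C^*$-simple group, equality forces the generated $C^*$-algebra to have a unique trace and to have the reduced $C^*$-algebra as its only simple quotient. This applies to all extremal unitaries in Pisier's inequality.

The bounds are explicit. In a Ramanujan quantum expander of dimension $D$, all nontrivial words of length at most $c\log\log D$ have negligible normalized trace.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group and let $\mu$ be a symmetric probability measure whose support generates $\Gamma$. For a unitary representation $\pi$ and $a\in\ell^1(\Gamma)$ put $\pi(a)=\sum_g a(g)\pi(g)$. Let $\lambda$ be the left regular representation. The {\bf spectral radius} of the random walk is $\rho=\|\lambda(\mu)\|$. Every unitary representation satisfies
\begin{equation}\label{e:pisier}
\rho(\pi):=\|(\pi\otimes\bar\pi)(\mu)\|\ \ge\ \rho .
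\end{equation}
This is Pisier's inequality \cite{pisier}. It was stated for free groups, but its proof works in general. Its finite dimensional counterpart is the Alon--Boppana bound for quantum expanders \cite{hastings}. We call $\pi$ {\bf Ramanujan} if $\rho(\pi)=\rho$.

The problem we address is what equality in \eqref{e:pisier} says about $\pi$. The answer has been known in special cases. By Kesten's theorem \cite{kesten}, the regular representation of a quotient $\Gamma/H$ is Ramanujan exactly when $H$ is amenable. Ab\'ert, Glasner and Vir\'ag showed that infinite Ramanujan unimodular random graphs are trees \cite{agv} and extended Kesten's theorem to invariant random subgroups \cite{agv2}. Fr\k{a}czyk \cite{fraczyk} treated uniformly recurrent subgroups. All of these results concern permutation representations.

For general unitaries, the closest earlier results are about free groups. Lehner \cite{lehner} characterized equality for unitaries coming from a regular representation, and obtained some metric estimates for abstract extremal unitaries. Cadilhac and Collins \cite{cc} proved that for the simple random walk on a free group, unitaries in a finite von Neumann algebra give equality only if they are free Haar unitaries. To our knowledge, the problem was open for characters of general groups. For unitaries that do not lie in a finite von Neumann algebra, it was open even for free groups.

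A {\bf character} is a positive definite function $\tau$ on $\Gamma$ that is conjugation invariant and has $\tau(e)=1$. We do not ask it to be extremal. For a positive definite function $\varphi$ with $\varphi(e)=1$ and for $p>0$, let
\[
\rho_p(\varphi)=\limsup_{n\to\infty}\Big(\sum_{g\in\Gamma}\mu^{*n}(g)\,|\varphi(g)|^p\Big)^{1/n}.
\]
The term $g=e$ shows that $\rho_p(\varphi)\ge\rho$. If $\pi_\tau$ is the GNS representation of a character $\tau$, then $\rho_2(\tau)=\rho(\pi_\tau)$ (see Lemma \ref{l:spectral}). Let $\Rad(\Gamma)$ denote the {\bf amenable radical}, the largest amenable normal subgroup of $\Gamma$.

\begin{theorem}\label{t:char}
Let $\tau$ be a character of $\Gamma$ and let $p>0$. Then $\rho_p(\tau)=\rho$ if and only if $\tau$ vanishes outside $\Rad(\Gamma)$. In particular, $\pi_\tau$ is Ramanujan if and only if $\tau$ vanishes outside $\Rad(\Gamma)$.
\end{theorem}

So when the amenable radical is trivial, the value of one norm distinguishes the regular character from all the others. Kesten's theorem is the case where $\tau$ is the indicator of a normal subgroup, and the theorem of Cadilhac and Collins is the case of the simple random walk on a free group.

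The result passes to the invariant random positive definite functions of Alekseev and Brugger \cite{ab}.

\begin{corollary}\label{c:random}
Let $\varphi$ be a random positive definite function with $\varphi(e)=1$ whose law is conjugation invariant, and let $p>0$. Then $\rho_p(\varphi)=\rho$ a.s.\ if and only if $\varphi$ vanishes outside $\Rad(\Gamma)$ a.s.
\end{corollary}

For the indicator of an invariant random subgroup this is the main theorem of \cite{agv2} together with that of Bader, Duchesne and L\'ecureux \cite{bdl}. It also gives a Kesten theorem for an invariant random von Neumann subalgebra $\mathcal A$ of $L(\Gamma)$. The function $\varphi_{\mathcal A}(g)=\|E_{\mathcal A}(\lambda(g))\|_2^2$ is positive definite and depends equivariantly on $\mathcal A$ (see \cite{fot}). It vanishes at $g$ exactly when $\lambda(g)$ is orthogonal to $\mathcal A$. Hence $\rho_1(\varphi_{\mathcal A})=\rho$ a.s.\ if and only if $\mathcal A\subseteq L(\Rad(\Gamma))$ a.s. This inclusion was proved for amenable $\mathcal A$ in \cite{aho}.

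\subsection{Explicit estimates}

A {\bf weight} is a nonzero, symmetric, summable function $\nu:\Gamma\to[0,\infty)$. Let $r_\nu=\|\lambda(\nu)\|$, and let $m_\nu$ be the spectral measure of $\lambda(\nu)$ at $\delta_e$. For a finitely supported $a:\Gamma\to\mathbb C$ with $\supp a\subseteq\supp\nu$, put
\[
\tau(a)=\sum_g a(g)\tau(g),\qquad \|a\|_\nu^2=\sum_{g\in\supp\nu}\frac{|a(g)|^2}{\nu(g)} .
\]
The next theorem bounds the growth of the spectral radius in terms of how far $\tau$ is from being continuous on the reduced $C^*$-algebra. It holds at every finite time.

\begin{theorem}\label{t:explicit}
Let $\tau$ be a character, $\nu$ a weight and $a\ne0$ as above. Then for all $n\ge1$ and $\eta>0$,
\[
\Big(\sum_g\nu^{*2n}(g)|\tau(g)|^2\Big)^{1/2n}\ge\ m_\nu\big([r_\nu-\eta,r_\nu]\big)^{1/n}\left(r_\nu-2\eta+\frac{\big(|\tau(a)|-\|\lambda(a)\|\big)_+^2}{\|a\|_\nu^2}\right).
\]
In particular, if $\supp a\subseteq\supp\mu$, then
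\[
\rho_2(\tau)\ge\rho+\frac{\big(|\tau(a)|-\|\lambda(a)\|\big)_+^2}{\|a\|_\mu^2}.
\]
\end{theorem}

We apply this to matrices. Let $N\ge2$, $d=2N$ and $q=d-1$. For $u_1,\dots,u_N\in U(D)$ consider the quantum channel
\[
\Phi(Z)=\frac1d\sum_{i=1}^N\big(u_iZu_i^*+u_i^*Zu_i\big),
\]
and let $\rho_0(u)$ be its norm on the traceless matrices with the Hilbert--Schmidt inner product. The tuple $u$ is a {\bf Ramanujan quantum expander} if $\rho_0(u)\le2\sqrt q/d$. For a word $w$ in the free group $\F_N$, let $u_w$ be the corresponding product and let $|w|$ be the length of $w$.

\begin{theorem}\label{t:quantum}
Let $D\ge16$ and
\[
\delta=\Big(\rho_0(u)-\frac{2\sqrt q}{d}\Big)_++\frac{\log\log D}{\log D}.
\]
There is a constant $C$ depending only on $N$ such that every $w\ne e$ satisfies
\[
\Big|\frac1D\Tr u_w\Big|^2\le C\,q^{|w|/2}\,\delta\,\log^3(2/\delta).
\]
\end{theorem}

Fix $\gamma<2$. For Ramanujan quantum expanders, the theorem shows that the normalized traces of all nontrivial words of length at most $\gamma\log_q\log D$ tend to zero uniformly as $D\to\infty$. This is the quantum analogue of the $\log\log$ bound of \cite{agv} on the essential girth of Ramanujan graphs. For a fixed word, convergence without a rate can also be deduced from \cite{cc}.

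\subsection{Limits and arbitrary representations}

Let $(\pi_k)$ be finite dimensional unitary representations of $\Gamma$, with normalized characters $\tau_k$. Call the sequence {\bf weakly Ramanujan} if for every $\varepsilon>0$ the proportion of eigenvalues of $(\pi_k\otimes\bar\pi_k)(\mu)$ in $[-\rho-\varepsilon,\rho+\varepsilon]$ tends to $1$.

\begin{theorem}\label{t:weak}
The sequence $(\pi_k)$ is weakly Ramanujan if and only if $\tau_k(g)\to0$ for every $g\notin\Rad(\Gamma)$.
\end{theorem}

A general representation need not come with a trace. We show that the Ramanujan property produces one. Let $C^*_\pi(\Gamma)$ be the $C^*$-algebra generated by $\pi(\Gamma)$. The group is {\bf $C^*$-simple} if $C^*_\lambda(\Gamma)$ is simple. Examples are nonabelian free groups and torsion-free non-elementary hyperbolic groups.

\begin{theorem}\label{t:rep}
Let $\pi$ be a Ramanujan representation. Then some nonzero representation is weakly contained in both $\pi$ and $\lambda$. If $\Gamma$ is $C^*$-simple, then moreover
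\begin{enumerate}
\item $\pi(g)\mapsto\lambda(g)$ extends to a surjective $*$-homomorphism $C^*_\pi(\Gamma)\to C^*_\lambda(\Gamma)$;
\item its kernel contains every proper closed ideal of $C^*_\pi(\Gamma)$;
\item $C^*_\pi(\Gamma)$ has exactly one tracial state.
\end{enumerate}
\end{theorem}

The original form of Pisier's inequality says that $\|\sum_{i=1}^n u_i\otimes\bar u_i\|\ge2\sqrt{n-1}$ for any unitaries $u_i$. The right side equals $\|\sum_{i=1}^n\lambda(g_i)\|$, where $g_1,\dots,g_n$ are free generators \cite{ao}.

\begin{corollary}\label{c:pisier}
Let $n\ge3$ and $c_1,\dots,c_n>0$. Let $u_1,\dots,u_n$ be unitaries on a Hilbert space with
\[
\Big\|\sum_i c_i\,u_i\otimes\bar u_i\Big\|=\Big\|\sum_i c_i\lambda(g_i)\Big\|.
\]
Then the $C^*$-algebra generated by $u_1^*u_2,\dots,u_1^*u_n$ has a unique tracial state, and under this state the generators are free Haar unitaries. Its only simple quotient is $C^*_\lambda(\F_{n-1})$. In particular, $\|\sum_i A_i\otimes u_i\|\ge\|\sum_i A_i\otimes\lambda(g_i)\|$ for all square matrices $A_i$ of equal size.
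\end{corollary}

Unlike Theorem \ref{t:char}, Theorem \ref{t:rep} gives only a necessary condition. In Section \ref{s:examples} we show that the kernel in it can be nonzero. We also show that for general representations the Ramanujan property depends on $\mu$, so no condition on $\pi$ alone can be equivalent to it.

\subsection{The basic method}

We follow the rewiring argument of Ab\'ert, Glasner and Vir\'ag \cite{agv}. Call a word $(g_1,\dots,g_n)$ a {\bf nullcycle} if its product is $e$. Such a word gives a closed walk in every Schreier graph of $\Gamma$. To find exponentially more closed walks, one changes a nullcycle at linearly many places, using short cycles of the graph. The argument of \cite{agv} has three ingredients. Mass transport shows that every position along a random nullcycle sees the same average supply of short cycles. The inequality of arithmetic and geometric means turns this average into an exponential rate. Finally, operator norms on the fundamental group bound the chance that the changes cancel.

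For a character there is no graph. A word has only a complex amplitude $\tau(g_1\cdots g_n)$. We can no longer discard the walks that we do not understand, or count within equivalence classes.

We keep the three ingredients and replace the counting by a second moment argument. Extra letters $g$ are inserted into nullcycles with complex weights $t\,a(g)$, where $t>0$. Conjugation invariance of $\tau$ plays the role of mass transport: an insertion is worth $t\,\tau(a)$ on average, wherever it is made. By Jensen's inequality, the total amplitude of the rewired nullcycles grows at rate at least $r_\nu+t\,\tau(a)$. The same word may arise from many rewirings. The second moment of this multiplicity grows at rate at most $r_\nu+2t\|\lambda(a)\|+t^2\|a\|_\nu^2$. When $\tau(a)>\|\lambda(a)\|$ and $t$ is small, the gain exceeds the cost.

The operator form of the Cauchy--Schwarz inequality that we use is due to Haagerup \cite{haagerup85}. At $t=0$ the argument reduces to a standard proof of \eqref{e:pisier} by Fell absorption, see \cite{pisier}. The last step of Theorem \ref{t:char} uses the description of the traces on $C^*_\lambda(\Gamma)$ by Breuillard, Kalantar, Kennedy and Ozawa \cite{bkko}.

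\subsection{Open problems}

We do not know whether the logarithmic loss in Theorem \ref{t:quantum} is needed.

\begin{problem}
Let $\mu$ be uniform on the generators of $\F_N$ and their inverses, and let $w\ne e$. Is there $c_w>0$ such that $\rho_2(\tau)\ge\rho+c_w|\tau(w)|^2$ for every character $\tau$?
\end{problem}

A partial converse of Theorem \ref{t:rep} may hold if the measure is allowed to vary.

\begin{problem}
Let $\Gamma$ be $C^*$-simple and let $\pi$ satisfy the three conclusions of Theorem \ref{t:rep}. Is $\pi$ Ramanujan for some symmetric generating measure?
\end{problem}

\medskip

Section \ref{s:prelim} collects the results that we quote. Section \ref{s:rewire} estimates the two moments of the rewired nullcycles. In Section \ref{s:char} we prove Theorems \ref{t:explicit}, \ref{t:char} and \ref{t:weak} and Corollary \ref{c:random}. Section \ref{s:rep} treats arbitrary representations and Section \ref{s:quantum} treats quantum expanders; these two sections are independent of each other. Section \ref{s:examples} contains the examples.

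\section{Preliminaries}\label{s:prelim}

We identify finitely supported functions on $\Gamma$ with elements of the group algebra $\mathbb C\Gamma$, and write $a^*(g)=\overline{a(g^{-1})}$. Products and complex conjugates of positive definite functions are positive definite. For every unitary representation $\sigma$, the representation $\sigma\otimes\lambda$ is a multiple of $\lambda$. We use the following published results.

\begin{itemize}
\item[(F1)] If $H$ is an amenable normal subgroup, then $\|\lambda_{\Gamma/H}(\mu)\|=\rho$ \cite{kesten}.
\item[(F2)] Every tracial state on $C^*_\lambda(\Gamma)$ vanishes at $\lambda(g)$ for $g\notin\Rad(\Gamma)$ \cite[Theorem 4.1]{bkko}.
\item[(F3)] If $\Gamma$ is $C^*$-simple, $a\in\mathbb C\Gamma$ and $\varepsilon>0$, then some convex combination $a'$ of the conjugates $x^{-1}ax$, $x\in\Gamma$, satisfies $\|\lambda(a')-a(e)I\|<\varepsilon$ \cite{haagerup16,kennedy}. For nonabelian free groups, this and $C^*$-simplicity are due to Powers \cite{powers}.
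\item[(F4)] If $a\in\mathbb C\F_N$ is supported on words of length $L$, then $\|\lambda(a)\|\le(L+1)\|a\|_2$ \cite{haagerup79}.
\item[(F5)] The adjacency operator of the $d$-regular tree has spectrum $[-2\sqrt q,2\sqrt q]$. Its spectral measure at a vertex has density $d\sqrt{4q-x^2}/(2\pi(d^2-x^2))$ \cite{kesten}.
\end{itemize}

\subsection*{Spectral measures}

Let $\psi\ge0$ be positive definite with $\psi(e)=1$, and let $(\sigma,\xi)$ be its GNS representation and cyclic vector. Let $\kappa_\psi$ be the spectral measure of $\sigma(\mu)$ at $\xi$. Then
\begin{equation}\label{e:moments}
\sum_g\mu^{*n}(g)\psi(g)=\int x^n\,d\kappa_\psi(x).
\end{equation}
It follows that $\rho_1(\psi)=\max\{|x|:x\in\supp\kappa_\psi\}$.

To reach elements outside $\supp\mu$ we use the weights
\[
\nu_K=\delta_e+\mu+\dots+\mu^{*K}=Q_K(\mu),\qquad Q_K(x)=1+x+\dots+x^K .
\]
Every finite subset of $\Gamma$ lies in $\supp\nu_K$ when $K$ is large.

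\begin{lemma}[Top of the spectrum]\label{l:spectral}
\ 
\begin{enumerate}
\item[(a)] For every weight $\nu$ we have $r_\nu\in\supp m_\nu$. There are finitely supported nonnegative unit vectors $f_k\in\ell^2(\Gamma)$ with $\ip{\lambda(\nu)f_k}{f_k}\to r_\nu$.
\item[(b)] We have $r_{\nu_K}=Q_K(\rho)$. If $f_k$ are unit vectors with $\ip{\lambda(\mu)f_k}{f_k}\to\rho$, then $\ip{\lambda(\nu_K)f_k}{f_k}\to Q_K(\rho)$.
\item[(c)] For every character $\tau$ we have $\rho_2(\tau)=\rho(\pi_\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $|\ip{\lambda(\nu)f}{f}|\le\ip{\lambda(\nu)|f|}{|f|}$, the vectors $f_k$ exist and $r_\nu$ lies in the spectrum of $\lambda(\nu)$. A spectral projection of $\lambda(\nu)$ commutes with right translations, so it is zero if it annihilates $\delta_e$. Hence $\supp m_\nu$ is the whole spectrum.

(b) On $[-\rho,\rho]$ we have $|Q_K|\le Q_K(\rho)$, and $\rho$ lies in the spectrum of $\lambda(\mu)$. The spectral measures of $\lambda(\mu)$ at $f_k$ are supported in $[-\rho,\rho]$ and their means tend to $\rho$. So they converge weakly to the point mass at $\rho$.

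(c) Let $\Omega$ be the cyclic vector of $\pi_\tau$. As $\tau$ is conjugation invariant, the formula $\pi'(g)\pi_\tau(x)\Omega=\pi_\tau(xg^{-1})\Omega$ defines a unitary representation. It commutes with $\pi_\tau$ and has $\Omega$ as a cyclic vector. Therefore $\Omega\otimes\bar\Omega$ is cyclic for the commutant of $(\pi_\tau\otimes\bar\pi_\tau)(\mu)$. As in (a), the spectral measure at this vector has the whole spectrum as its support. That measure is $\kappa_{|\tau|^2}$.
\end{proof}

\section{Rewired nullcycles}\label{s:rewire}

In this section we fix a weight $\nu$, a unitary representation $\pi$ on a Hilbert space $\mathcal H$, a number $t\ge0$, and an element $a=a^*\in\mathbb C\Gamma$ supported in $\supp\nu$. On $\mathcal H\otimes\ell^2(\Gamma)$ define the self-adjoint operators
\[
S=\sum_g\nu(g)\,\pi(g)\otimes\lambda(g),\qquad V=\pi(a)\otimes I,\qquad X=S+tV .
\]
For $\xi\in\mathcal H$, expanding the power gives
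\begin{equation}\label{e:expand}
\ip{X^n(\xi\otimes\delta_e)}{\xi\otimes\delta_e}=\sum_{g_1,\dots,g_n}\ip{\pi(g_1\cdots g_n)\xi}{\xi}\sum_J\ \prod_{j\in J}t\,a(g_j)\prod_{j\notin J}\nu(g_j).
\end{equation}
Here $J$ runs over the subsets of $\{1,\dots,n\}$ such that deleting the letters at the positions in $J$ leaves a nullcycle. So \eqref{e:expand} is the total amplitude of the rewired nullcycles, and the inner sum is the weighted multiplicity of the word $(g_1,\dots,g_n)$.

\subsection{The multiplicity of a rewiring}

\begin{lemma}[Second moment]\label{l:second}
Let $y\ge r_\nu+2t\|\lambda(a)\|+t^2\|a\|_\nu^2$. For all unit vectors $\xi\in\mathcal H$ and $f\in\ell^2(\Gamma)$ and all $n\ge1$,
\begin{equation}\label{e:second}
\big|\ip{X^n(\xi\otimes f)}{\xi\otimes f}\big|^2\le y^n\sum_g\nu^{*n}(g)\,|\ip{\pi(g)\xi}{\xi}|^2 .
\end{equation}
Moreover, $\|X\|^2\le y\,\|(\pi\otimes\bar\pi)(\nu)\|$.
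\end{lemma}

\begin{proof}
For $g\in\supp\nu$ put
\[
b_g=\nu(g)^{1/2}\lambda(g)+t\,\nu(g)^{-1/2}a(g)\,I .
\]
Then $X=\sum_g\nu(g)^{1/2}\pi(g)\otimes b_g$. This sum and the ones below converge absolutely, since $\nu$ is summable and $a$ has finite support. We get
\[
\ip{X^n(\xi\otimes f)}{\xi\otimes f}=\sum_{g_1,\dots,g_n}\Big(\prod_j\nu(g_j)^{1/2}\Big)\ip{\pi(g_1\cdots g_n)\xi}{\xi}\,\ip{b_{g_1}\cdots b_{g_n}f}{f}.
\]
By the Cauchy--Schwarz inequality, the left side of \eqref{e:second} is at most
\[
\Big(\sum_g\nu^{*n}(g)|\ip{\pi(g)\xi}{\xi}|^2\Big)\sum_{g_1,\dots,g_n}|\ip{b_{g_1}\cdots b_{g_n}f}{f}|^2 .
\]
The last sum equals $\ip{Y^n(f\otimes\bar f)}{f\otimes\bar f}$, where $Y=\sum_g b_g\otimes\bar b_g$ and the bar denotes entrywise conjugation. Multiplying out,
\[
Y=\sum_g\nu(g)\,\lambda(g)\otimes\lambda(g)+t\,\lambda(\bar a)\otimes I+t\,I\otimes\lambda(a)+t^2\|a\|_\nu^2\,I\otimes I .
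\]
The first term has norm $r_\nu$, because $\lambda\otimes\lambda$ is a multiple of $\lambda$. Also $\|\lambda(\bar a)\|=\|\lambda(a)\|$. So $\|Y\|\le y$, and \eqref{e:second} follows.

Let $R=\|(\pi\otimes\bar\pi)(\nu)\|$. The sum in \eqref{e:second} equals $\ip{(\pi\otimes\bar\pi)(\nu)^n(\xi\otimes\bar\xi)}{\xi\otimes\bar\xi}$, so it is at most $R^n$. Therefore the spectral measure of $X$ at $\xi\otimes f$ is supported in $[-\sqrt{yR},\sqrt{yR}]$. The spectral subspace of this interval is closed and contains all product vectors, so it is the whole space.
\end{proof}

\subsection{The total amplitude}

\begin{lemma}[First moment]\label{l:first}
Let $\pi=\pi_\tau$ for a character $\tau$, with cyclic vector $\Omega$, and let $\eta>0$. Put $\theta=m_\nu([r_\nu-\eta,r_\nu])$. There is a real number $x\ge r_\nu-\eta+t\,\tau(a)$ such that for all $n\ge1$,
\[
\ip{X^{2n}(\Omega\otimes\delta_e)}{\Omega\otimes\delta_e}\ge\theta\,x^{2n}.
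\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the von Neumann algebra generated by the operators $\pi(g)\otimes\lambda(h)$, and let $\cT$ be the vector state of $\Omega\otimes\delta_e$ on $\mathcal M$. Then $\cT(\pi(g)\otimes\lambda(h))=\tau(g)\delta_e(h)$. This is a character of $\Gamma\times\Gamma$, so $\cT$ is a trace.

Only nullcycles contribute to $\cT(S^k)$ and to $\cT(S^kV)$. Thus for all $k\ge0$,
\[
\cT(S^k)=\nu^{*k}(e),\qquad \cT(S^kV)=\nu^{*k}(e)\,\tau(a).
\]
A compactly supported complex measure on the line is determined by its moments. So for every bounded Borel function $h$,
\begin{equation}\label{e:transport}
\cT(h(S))=\int h\,dm_\nu,\qquad \cT(h(S)V)=\tau(a)\int h\,dm_\nu .
\end{equation}

Let $E$ be the spectral projection of $S$ for the interval $[r_\nu-\eta,r_\nu]$. Then $\cT(E)=\theta$, which is positive by Lemma \ref{l:spectral}(a). Define a state on $\mathcal M$ by $\omega(Z)=\cT(EZE)/\theta$. We have $\omega(S)\ge r_\nu-\eta$. Since $\cT$ is a trace, \eqref{e:transport} gives $\omega(V)=\cT(EV)/\theta=\tau(a)$. So $x=\omega(X)$ satisfies the required lower bound. By the trace property again and by Jensen's inequality,
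\[
\cT(X^{2n})=\cT(EX^{2n}E)+\cT\big((1-E)X^{2n}(1-E)\big)\ge\theta\,\omega(X^{2n})\ge\theta\,x^{2n}.\qedhere
\]
\end{proof}

\section{The spectral radius of a character}\label{s:char}

\subsection{The explicit bound}

\begin{proof}[Proof of Theorem \ref{t:explicit}]
Put $\alpha=|\tau(a)|$, $\beta=\|\lambda(a)\|$ and $\chi=\|a\|_\nu$. Choose a complex number $z$ with $|z|=1$ and $z\tau(a)=\alpha$, and let $a'=(za+\bar za^*)/2$. Then $a'$ is self-adjoint, $\tau(a')=\alpha$ and $\|\lambda(a')\|\le\beta$. As $\nu$ is symmetric, $a'$ is supported in $\supp\nu$ and $\|a'\|_\nu\le\chi$.

Apply Lemmas \ref{l:second} and \ref{l:first} to $a'$ and $\pi_\tau$, with
\[
t=\frac{(\alpha-\beta)_+}{\chi^2},\qquad y=r_\nu+2t\beta+t^2\chi^2 .
\]
They give
\[
\theta^2x^{4n}\le y^{2n}\sum_g\nu^{*2n}(g)|\tau(g)|^2 ,
\]
so the left side in the theorem is at least $\theta^{1/n}x^2/y$. Finally,
\[
\frac{x^2}{y}\ge2x-y\ge r_\nu-2\eta+2t(\alpha-\beta)-t^2\chi^2=r_\nu-2\eta+\frac{(\alpha-\beta)_+^2}{\chi^2}.
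\]
This is the first claim. Letting $n\to\infty$ and then $\eta\to0$, we obtain
\begin{equation}\label{e:limit}
\liminf_{n\to\infty}\Big(\sum_g\nu^{*2n}(g)|\tau(g)|^2\Big)^{1/2n}\ge r_\nu+\frac{(\alpha-\beta)_+^2}{\chi^2}.
\end{equation}
The second claim is the case $\nu=\mu$.
\end{proof}

\subsection{Kesten's theorem for characters}

\begin{proof}[Proof of Theorem \ref{t:char}]
Let $\varphi$ be any normalized positive definite function that vanishes outside $H=\Rad(\Gamma)$. By (F1),
\begin{equation}\label{e:easy}
\sum_g\mu^{*n}(g)|\varphi(g)|^p\le\mu^{*n}(H)\le\|\lambda_{\Gamma/H}(\mu)\|^n=\rho^n ,
\end{equation}
so $\rho_p(\varphi)=\rho$. This proves one direction.

Now assume that $\rho_p(\tau)=\rho$. Choose an integer $k$ with $2k\ge p$. The pointwise power $\tau'=\tau^k$ is a character, and $|\tau'|^2\le|\tau|^p$. So $\kappa=\kappa_{|\tau'|^2}$ is supported in $[-\rho,\rho]$.

Let $0\ne a\in\mathbb C\Gamma$, and take $K$ with $\supp a\subseteq\supp\nu_K$. By \eqref{e:moments} and Lemma \ref{l:spectral}(b),
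\[
\sum_g\nu_K^{*2n}(g)|\tau'(g)|^2=\int Q_K^{2n}\,d\kappa\le Q_K(\rho)^{2n}=r_{\nu_K}^{2n}.
\]
Comparing with \eqref{e:limit} for $\tau'$ and $\nu_K$, we get $|\tau'(a)|\le\|\lambda(a)\|$. Since $a$ was arbitrary, $\tau'$ extends to a unital functional of norm one on $C^*_\lambda(\Gamma)$. This functional is a tracial state. By (F2), $\tau'$ vanishes outside $\Rad(\Gamma)$, and hence so does $\tau$.

The last sentence of the theorem follows from Lemma \ref{l:spectral}(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:random}]
One direction is \eqref{e:easy}. For the other, assume that $\rho_p(\varphi)=\rho$ a.s., and choose an integer $k$ with $2k\ge p$. Almost surely, $\psi=|\varphi|^{2k}$ is positive definite and $\kappa_\psi$ is supported in $[-\rho,\rho]$. So by \eqref{e:moments}, $\sum_g\mu^{*n}(g)\psi(g)\le\rho^n$ for all $n$. Taking expectations, the character $\tau=\mathbf E\psi$ has $\rho_1(\tau)=\rho$. By Theorem \ref{t:char}, $\mathbf E|\varphi(g)|^{2k}=0$ for each of the countably many $g\notin\Rad(\Gamma)$.
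\end{proof}

\subsection{Weakly Ramanujan sequences}

\begin{proof}[Proof of Theorem \ref{t:weak}]
The set of characters is compact and metrizable under pointwise convergence. Each of the two conditions holds for a sequence exactly when every subsequence has a further subsequence that satisfies it. So we may assume that $\tau_k$ converges to a character $\tau$.

The eigenvalue distribution of $(\pi_k\otimes\bar\pi_k)(\mu)$ is supported in $[-1,1]$ and has $n$th moment $\sum_g\mu^{*n}(g)|\tau_k(g)|^2$. By dominated convergence, these distributions converge weakly to $\kappa_{|\tau|^2}$. Hence the sequence is weakly Ramanujan if and only if $\kappa_{|\tau|^2}$ is supported in $[-\rho,\rho]$, that is, if and only if $\rho_2(\tau)=\rho$. Now apply Theorem \ref{t:char}.
\end{proof}

\section{Ramanujan representations}\label{s:rep}

Without conjugation invariance, the value of an insertion depends on where it is made. The first moment then sees an average of conjugates of $a$. For a finitely supported unit vector $f\ge0$ in $\ell^2(\Gamma)$, put
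\[
A_f(a)=\sum_x f(x)^2\,x^{-1}ax\ \in\ \mathbb C\Gamma .
\]

\begin{proposition}[Averages of conjugates]\label{p:average}
Let $\pi$ be a unitary representation, $\nu$ a weight and $R=\|(\pi\otimes\bar\pi)(\nu)\|$. Let $0\ne a=a^*\in\mathbb C\Gamma$ be supported in $\supp\nu$. Then $R\ge r_\nu$, and for every $f$ as above,
\[
\|\pi(A_f(a))\|\le\|\lambda(a)\|+\|a\|_\nu\big(R+r_\nu-2\ip{\lambda(\nu)f}{f}\big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $\xi\in\mathcal H$ be a unit vector, and consider the unit vector
\[
\zeta=\sum_x f(x)\,\pi(x)\xi\otimes\delta_x .
\]
We have $\ip{(\pi(g)\otimes\lambda(g))\zeta}{\zeta}=\sum_xf(x)f(gx)$. So, with the notation of Section \ref{s:rewire},
\[
\ip{S\zeta}{\zeta}=\ip{\lambda(\nu)f}{f}=:s,\qquad \ip{V\zeta}{\zeta}=\ip{\pi(A_f(a))\xi}{\xi}=:\alpha .
\]
Thus $\|X\|\ge s+t\alpha$. Let $\beta=\|\lambda(a)\|$, $\chi=\|a\|_\nu$, $t=(\alpha-\beta)_+/\chi^2$ and $y=r_\nu+2t\beta+t^2\chi^2$. By Lemma \ref{l:second},
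\[
R\ge\frac{\|X\|^2}{y}\ge2\|X\|-y\ge2s-r_\nu+\frac{(\alpha-\beta)_+^2}{\chi^2}.
\]
By Lemma \ref{l:spectral}(a), $s$ can be arbitrarily close to $r_\nu$, so $R\ge r_\nu$. The last display also gives $\alpha\le\beta+\chi(R+r_\nu-2s)^{1/2}$. The operator $\pi(A_f(a))$ is self-adjoint. Applying the bound to both $a$ and $-a$ and taking the supremum over $\xi$ completes the proof.
\end{proof}

In particular, we have reproved \eqref{e:pisier}.

\begin{proof}[Proof of Theorem \ref{t:rep}]
Take $f_k$ as in Lemma \ref{l:spectral}(a) for the weight $\mu$. Since $\pi$ is Ramanujan, $\|(\pi\otimes\bar\pi)(\nu_K)\|\le Q_K(\rho)=r_{\nu_K}$ for all $K$. By Proposition \ref{p:average} and Lemma \ref{l:spectral}(b), every self-adjoint $a\in\mathbb C\Gamma$ satisfies
\begin{equation}\label{e:tempered}
\limsup_{k\to\infty}\|\pi(A_{f_k}(a))\|\le\|\lambda(a)\|.
\end{equation}

Fix a unit vector $\xi$, and let $\psi$ be a weak$^*$ cluster point of the states
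\[
b\mapsto\sum_xf_k(x)^2\,\ip{b\,\pi(x)\xi}{\pi(x)\xi}
\]
on $C^*_\pi(\Gamma)$. By \eqref{e:tempered}, $|\psi(\pi(a))|\le\|\lambda(a)\|$ for self-adjoint $a$. For general $a$ the same bound follows by passing to $(za+\bar za^*)/2$ with a suitable $|z|=1$. So $\psi\circ\pi$ also defines a state on $C^*_\lambda(\Gamma)$. Its GNS representation is weakly contained in both $\pi$ and $\lambda$.

Now assume that $\Gamma$ is $C^*$-simple. For $b\in C^*_\pi(\Gamma)$, let $\mathcal C(b)$ be the norm closed convex hull of $\{\pi(x)^*b\,\pi(x):x\in\Gamma\}$. Let $a\in\mathbb C\Gamma$ be self-adjoint and $\varepsilon>0$, and take $a'$ from (F3). Applying \eqref{e:tempered} to $a'-a(e)\delta_e$ gives
\[
\limsup_{k\to\infty}\|\pi(A_{f_k}(a'))-a(e)I\|\le\varepsilon .
\]
Each $\pi(A_{f_k}(a'))$ lies in $\mathcal C(\pi(a))$. Since $\varepsilon$ is arbitrary, $a(e)I\in\mathcal C(\pi(a))$.

In particular, $|a(e)|\le\|\pi(a)\|$ for self-adjoint $a$, and hence for all $a$. So $\pi(a)\mapsto a(e)$ extends to a tracial state $\tau_0$ on $C^*_\pi(\Gamma)$. Its GNS representation is the surjection $\Lambda:C^*_\pi(\Gamma)\to C^*_\lambda(\Gamma)$ with $\Lambda(\pi(g))=\lambda(g)$. This proves the first claim.

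Convex combinations of conjugations are contractions. So by density,
\begin{equation}\label{e:dixmier}
\tau_0(b)I\in\mathcal C(b)\qquad\text{for every self-adjoint }b\in C^*_\pi(\Gamma).
\end{equation}
Let $\mathcal J$ be a proper closed ideal and $b\in\mathcal J$. Then $\mathcal C(b^*b)\subseteq\mathcal J$, so \eqref{e:dixmier} forces $\tau_0(b^*b)=0$. This means that $\Lambda(b)\delta_e=0$. As $\Lambda(b)$ commutes with right translations, $\Lambda(b)=0$. This proves the second claim.

Finally, every tracial state is constant on $\mathcal C(b)$, so by \eqref{e:dixmier} it equals $\tau_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pisier}]
We may assume that $\sum_ic_i=1$. Let $h_i=g_1^{-1}g_i$. Then $h_1=e$, and $h_2,\dots,h_n$ freely generate a subgroup $\Gamma\cong\F_{n-1}$. It is $C^*$-simple because $n\ge3$. Define $\pi$ by $\pi(h_i)=u_1^*u_i$, and let $c=\sum_ic_i\delta_{h_i}$. The measure $\mu=c^**c$ is symmetric and its support contains every $h_i$. The regular representation of $\F_n$ restricts to a multiple of that of $\Gamma$, so
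\[
\rho(\pi)=\Big\|\sum_ic_i\,u_i\otimes\bar u_i\Big\|^2=\Big\|\sum_ic_i\lambda(g_i)\Big\|^2=\|\lambda(c)\|^2=\rho .
\]
Theorem \ref{t:rep} now applies. The unique trace is $\tau_0$, which vanishes on all nontrivial words in the $u_1^*u_i$. The norm inequality holds because $\Lambda$ is completely contractive.
\end{proof}

\section{Traces of words in quantum expanders}\label{s:quantum}

In this section $\Gamma=\F_N$, the measure $\mu$ is uniform on the generators and their inverses, and $\rho=2\sqrt q/d$. The letters $c$ and $C$ denote positive constants that depend only on $N$.

We use the indicator $\sigma_L$ of the sphere of radius $L\ge1$ as a weight. We have $\sigma_1*\sigma_1=\sigma_2+d\,\delta_e$, and $\sigma_1*\sigma_L=\sigma_{L+1}+q\,\sigma_{L-1}$ for $L\ge2$. By induction, $\sigma_L=P_L(\mu/\rho)$, where
\[
P_L=q^{L/2}\big(U_L-q^{-1}U_{L-2}\big)=q^{L/2}\big(2T_L+(1-q^{-1})U_{L-2}\big).
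\]
Here $T_k$ and $U_k$ are the Chebyshev polynomials of the first and second kind, with $U_{-1}=0$.

\begin{lemma}[Spheres]\label{l:spheres}
Let $r=r_{\sigma_L}$ and $0<\delta\le1$. Then
\begin{enumerate}
\item[(a)] $1\le r\le(L+1)q^{L/2}$;
\item[(b)] $|P_L(x/\rho)|\le r\exp(L^2\delta/\rho)$ whenever $|x|\le\rho+\delta$;
\item[(c)] $m_{\sigma_L}\big([r-rL^2\delta/2,\,r]\big)\ge c\,\delta^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $U_k$ is a nonnegative combination of $T_0,\dots,T_k$. So $P_L=\sum_{k\le L}\gamma_kT_k$ with $\gamma_k\ge0$. By (F5), the spectrum of $\lambda(\mu)/\rho$ is $[-1,1]$. Hence
\[
r=\sum_k\gamma_k=P_L(1)=q^{L/2}\big(2+(1-q^{-1})(L-1)\big),
\]
which gives (a).

Let $s=\sqrt{2\delta/\rho}$. If $|x|\le\rho+\delta$, then $|x/\rho|\le\cosh s$. So $|T_k(x/\rho)|\le\cosh(ks)\le e^{L^2s^2/2}$ for $k\le L$, which gives (b).

For $0\le\phi\le\sqrt\delta$ we have $P_L(\cos\phi)=\sum_k\gamma_k\cos(k\phi)\ge r(1-L^2\delta/2)$. By (F5), in the variable $\phi$ the spectral measure of $\lambda(\mu)/\rho$ has density at least $c\sin^2\phi$. Integrating over $[0,\sqrt\delta]$ gives (c).
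\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quantum}]
Let $\tau(g)=D^{-1}\Tr u_g$. This is a character of $\F_N$, so we may assume that $w$ is cyclically reduced. Let $\ell=|w|\ge1$. Note that $|\tau|\le1$ and $\delta\le1+1/e$. So the claim is trivial, for $C$ large, unless $q^{\ell/2}\delta\le1$ and $\delta$ is below a small constant depending on $N$. We assume both. Put
\[
j=\lceil\log_q(1/\delta)\rceil+1,\qquad L=\ell+2j,\qquad n=\Big\lfloor\frac{\log D}{L\log d}\Big\rfloor .
\]
Then $L\le C\log(1/\delta)$. Since $D\ge16$, we also have $1/\delta\le\log D$. As $\delta$ is small, it follows that $L^2\delta\le1$ and $n\ge1$. Moreover,
\begin{equation}\label{e:n}
\frac{1+\log(1/\delta)}{n}\le\frac{CL\log\log D}{\log D}\le CL\delta .
\end{equation}

We first choose the insertions. Let $v$ be a letter that differs from the last letter of $w$ and from the inverse of its first letter. There are $M=q^{j-1}\ge1/\delta$ reduced words $x$ of length $j$ that end with $v$. For these $x$, the words $xwx^{-1}$ are reduced as written. So they are distinct and have length $L$. Let $a$ be the indicator of the set of these words. By (F4),
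\begin{equation}\label{e:a}
|\tau(a)|=M|\tau(w)|,\qquad\|\lambda(a)\|\le(L+1)\sqrt M,\qquad\|a\|_{\sigma_L}^2=M .
\end{equation}

Next we bound the left side of Theorem \ref{t:explicit}. The map $Z\mapsto u_gZu_g^*$ has trace $D^2|\tau(g)|^2$. Therefore
\[
\sum_g\sigma_L^{*2n}(g)|\tau(g)|^2=D^{-2}\Tr\big(P_L(\Phi/\rho)^{2n}\big).
\]
The identity matrix is an eigenvector of $P_L(\Phi/\rho)$ with eigenvalue $dq^{L-1}\le d^L$. It contributes at most $D^{-2}d^{2nL}\le1$. On its orthogonal complement, the eigenvalues of $\Phi$ have absolute value at most $\rho+\delta$. By Lemma \ref{l:spheres}(a) and (b),
\[
\sum_g\sigma_L^{*2n}(g)|\tau(g)|^2\le2\big(re^{L^2\delta/\rho}\big)^{2n}.
\]

Apply Theorem \ref{t:explicit} with $\nu=\sigma_L$ and $\eta=rL^2\delta/2$. By \eqref{e:a} and Lemma \ref{l:spheres}(c),
\[
r(1-L^2\delta)+\big(\sqrt M\,|\tau(w)|-L-1\big)_+^2\le r\,e^{L^2\delta/\rho}\Big(\frac{\sqrt2}{c\,\delta^{3/2}}\Big)^{1/n}\le r\,(1+CL^2\delta).
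\]
The last step uses \eqref{e:n} and $L^2\delta\le1$. Hence, by Lemma \ref{l:spheres}(a),
\[
M|\tau(w)|^2\le2(L+1)^2+CL^3q^{L/2}\delta .
\]
Now $1/M\le\delta$ and $q^{L/2}/M=q^{\ell/2+1}$. So $|\tau(w)|^2\le CL^3q^{\ell/2}\delta$, and the theorem follows from $L\le C\log(1/\delta)$.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{The tensor square is needed}

Let $\mu$ be uniform on the generators of $\F_N$ and their inverses. Let $\tau$ be the one dimensional character that sends each generator to $\sqrt{-1}$. Then $\pi_\tau(\mu)=0$, although $\tau$ vanishes nowhere. So a bound on $\|\pi_\tau(\mu)\|$ alone does not restrict the support of a complex valued character.

\subsection{Ramanujan representations that are not tempered}

Let $H$ be a subgroup and let $\pi$ be the representation on $\ell^2(\Gamma/H)$. View a vector $F\in\ell^2(\Gamma/H)\otimes\bar{\mathcal H}$ as a function on $\Gamma/H$ with values in $\bar{\mathcal H}$, and let $|F|$ be its pointwise norm. Then
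\[
|\ip{(\pi\otimes\bar\pi)(\mu)F}{F}|\le\ip{\pi(\mu)|F|}{|F|} .
\]
So $\pi$ is Ramanujan whenever the Schreier graph of $H$ has spectral radius $\rho$. Theorem \ref{t:rep} applies to all such graphs.

Take $\Gamma=\F_5$ with the uniform measure $\mu$ on the generators and their inverses, and let $H=\langle g_1,g_2\rangle$. The growth rate of $H$ in $\Gamma$ is $3=\sqrt q$. By Grigorchuk's cogrowth formula \cite{grigorchuk}, the Schreier graph of a subgroup with growth rate at most $\sqrt q$ has spectral radius $\rho$. So $\pi$ is Ramanujan, and the positive definite function $\mathbf 1_H$ has $\rho_p(\mathbf 1_H)=\rho$. As $\Rad(\F_5)$ is trivial, Theorem \ref{t:char} fails without conjugation invariance.

Let $\mu_H$ be uniform on $\{g_1^{\pm1},g_2^{\pm1}\}$. The vector $\delta_H$ is fixed by $H$, so $\|\pi(\mu_H)\|=1$, while $\|\lambda(\mu_H)\|=\sqrt3/2$. Hence the kernel in Theorem \ref{t:rep} is nonzero.

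Finally, let $\mu'=\frac9{10}\mu_H+\frac1{10}\mu$. Testing on $\delta_H\otimes\delta_H$ gives
\[
\|(\pi\otimes\bar\pi)(\mu')\|\ge\frac9{10}>\frac9{10}\cdot\frac{\sqrt3}2+\frac1{10}\ge\|\lambda(\mu')\|.
\]
So $\pi$ is Ramanujan for $\mu$ but not for $\mu'$. By Theorem \ref{t:char}, this cannot happen for the representation of a character.

\end{document}
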